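\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumitem}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\sF}{\mathsf{F}}
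\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The Ihara conjecture over function fields]{The Ihara conjecture for split groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

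\begin{abstract}
Let $G$ be a split adjoint group over a global function field $F$, and let $\ell$ be a prime, different from the characteristic, that exceeds the Coxeter number plus one. Let $f$ be a mod-$\ell$ automorphic eigenform on $G$ whose Galois parameters are irreducible with central centralizer. We prove that if $f$ is spherical at a place $v$, then it generates a generic representation of $G(F_v)$. This is the function field form, in every Dynkin type, of the conjecture of Clozel, Harris, and Taylor known as Ihara's lemma. Nothing is assumed about the residue field at $v$, the Satake parameter at $v$, or the level elsewhere.

It follows that the degeneracy maps from hyperspecial to Iwahori level are jointly injective, and that Ribet's level raising theorem holds for $G$.
\end{abstract}
\maketitle

\section{Ihara's lemma over function fields}

\subsection{Main results}
Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\FF_q$, with ring of adeles $\bA$. Let $G$ be a split semisimple group of adjoint type over $\FF_q$, with Borel subgroup $B=TU$, Weyl group $W$, and dual group $\hG$. Let $k=\overline{\FF}_\ell$. We assume that $\ell\nmid q$ and $\ell>h+1$, where $h$ is the largest Coxeter number of a simple factor of $G$, and we fix a square root of $q$.

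Fix a place $v$, with residue field $\FF_v$ of order $q_v$. Put $G_v:=G(F_v)$ and $K:=G(\cO_v)$, and let $I\subset K$ be the Iwahori subgroup defined by $B$. Let $N$ be a nonzero effective divisor prime to $v$, and let $K_N\subset G(\bA^v)$ be the principal congruence subgroup of level $N$. Our space of mod-$\ell$ automorphic forms is
$$S:=\{f:G(F)\backslash G(\bA)/K_N\to k \ :\ f\text{ is fixed by an open subgroup of }G_v\}.$$
Let $\TT$ be the tensor product of the spherical Hecke algebras at the places outside $N+v$. For a maximal ideal $\fm\subset\TT$, let $S_\fm$ be the union of the spaces $S[\fm^n]$.

A \emph{parameter} of $\fm$ is a continuous semisimple homomorphism $\rho:\Gal(\overline F/F)\to\hG(k)$ whose Frobenius classes match the Satake parameters of $\fm$ at almost all places. For cusp forms they were constructed by V.~Lafforgue \cite[\S13]{Laf}. We call $\fm$ \emph{stable} if the image of each of its parameters lies in no proper parabolic subgroup and has scheme-theoretic centralizer $Z(\hG)$. For $PGL_n$ this says that $\rho$ is irreducible, which is the non-Eisenstein condition of \cite{CHT}. For simple $G$ it is enough that one parameter act irreducibly on $\Lie\hG$, because then all of them do, by Chebotarev and Brauer--Nesbitt.

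Clozel, Harris, and Taylor consider a non-Eisenstein mod-$\ell$ eigenform $f$ on a definite unitary group over a number field, spherical at a split place. They conjecture that every irreducible submodule of the local representation generated by $f$ is generic (\cite[Conjecture I]{CHT}). Moss \cite{Moss} proved that the universal unramified module of $GL_n$ embeds in the space of Whittaker functions. He deduced that the conjecture is equivalent to the assertion that \emph{$f$ generates a generic representation}. In that form it makes sense for every split group.

In rank one the statement goes back to Ihara, and it was proved for Shimura curves, under various hypotheses, in \cite{DT,MS}. In higher rank, the results of Thorne \cite{Thorne}, Boyer \cite{Boyer} and Yang \cite{Yang} concern places where the group is $GL_n$, and they carry additional hypotheses. For instance, Yang assumes that $\ell$ is banal and that the Satake parameter is regular semisimple. Over a function field, the case of $PGL_n$ can be read off from the Fourier expansion of cusp forms. In the other Dynkin types a cusp form is not determined by its Whittaker coefficients, and we know of no earlier result.

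Let $\cM:=k[G_v/K]$, let $\cZ$ be the spherical Hecke algebra at $v$, and for a character $\lambda:\cZ\to k$ let $\cM_\lambda:=\cM\otimes_{\cZ,\lambda}k$ be the universal unramified module. Fix a nondegenerate character $\psi_0$ of $U(F_v)$ of conductor $\cO_v$. The normalized spherical Whittaker function defines a map
$$\Wh_\lambda:\cM_\lambda\to\Ind_{U(F_v)}^{G_v}\psi_0.$$

\begin{thm}\label{main}
Let $\fm$ be stable, and let $f\in S^K[\fm]$ be nonzero. Then the $k[G_v]$-module $\langle G_v\cdot f\rangle$ is generic. If $\cZ$ acts on $f$ by a character $\lambda$, then $\Wh_\lambda$ factors through the surjection $\cM_\lambda\to\langle G_v\cdot f\rangle$.
\end{thm}

We do not assume that $\ell$ is banal or quasi-banal at $v$, and there is no Taylor--Wiles hypothesis. Since $N$ may be enlarged, the level of $f$ away from $v$ is arbitrary.

Ihara's original lemma says that two degeneracy maps are jointly injective. For $G$ there are $|W|$ of them. Indeed, the Bernstein subalgebra $\cA\cong k[X_*(T)]$ of the Iwahori--Hecke algebra is free of rank $|W|$ over $\cZ=\cA^W$.

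\begin{thm}\label{degeneracy}
If $\fm$ is stable, the map
$$(S_\fm^K)^{\oplus|W|}\cong\cA\otimes_{\cZ}S_\fm^K\longrightarrow S_\fm^I,\qquad a\otimes f\mapsto af,$$
is injective.
\end{thm}

\subsection{Application to level raising}
As in Ribet's work on $GL_2$ \cite{Ribet}, Ihara's lemma produces congruences between forms of different levels.

\begin{cor}\label{raising}
Let $\fm$ be stable, and let $f\in S^K[\fm]$ be an eigenvector of $\cZ$ with Satake parameter $s$. Suppose that $\alpha(s)=q_v$ in $k$ for some root $\alpha$ of $\hG$. Then there is a cuspidal automorphic representation $\Pi$ of $G(\bA)$ over $\overline{\QQ}_\ell$, whose Hecke eigenvalues outside $N+v$ reduce to those of $f$, such that $\Pi^{K_NI}\neq0$ and $\Pi_v$ is ramified.
\end{cor}

\subsection{The method}
We prove the dual of Theorem~\ref{main}, which is a surjectivity statement. The guide is the categorical local Langlands correspondence \cite{Zhu}. There the Whittaker module corresponds to the structure sheaf of the stack of parameters, and $\cM$ corresponds to a quotient of it, the structure sheaf of the unramified locus. So one wants to know that the functor given by automorphic forms is right exact.

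We do not use that correspondence. Instead, Proposition~\ref{criterion} shows directly that the required surjectivity holds for a class of functors on Iwahori--Whittaker sheaves, provided they have no higher cohomology on central sheaves. We apply it to the cohomology of shtukas with one leg at $v$. A central sheaf can be moved to the generic point of $X$, and there stability forces the higher cohomology to vanish (Section~\ref{shtukas}). A computation with Deligne--Lusztig varieties (Section~\ref{finite}) turns the resulting surjection into a Whittaker vector.

The idea of deducing Ihara's lemma from a vanishing theorem and the uniformization of a basic locus appears in \cite{Thorne} and \cite{Yang}; the latter combines it with \cite{Zhu} and is the closest earlier work. In characteristic zero, Whittaker coefficients are related to the exactness of Hecke functors in \cite{FR}; see also \cite{GLR}. Section~\ref{shtukas} draws on arguments of Lafforgue--Zhu and Xue, which are credited where they occur.

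\subsection{Further questions}
We do not prove the conjecture of \cite{CHT} over number fields. Our argument uses shtukas attached to non-minuscule representations of $\hG$, and Shimura varieties supply only a limited range of representations.

The bound $\ell>h+1$ is needed for the tilting property (W3) below; see \cite{Taylor} for a recent approach to that property in small characteristic. Stability excludes endoscopic parameters as well as Eisenstein ones. In the proof of Theorem~\ref{main} it is used only through Proposition~\ref{generic}, and it would be interesting to extend that proposition to endoscopic parameters.

\section{Whittaker functions and the universal module}

Let $\varpi$ be a uniformizer at $v$. Write $e^\mu\in\cA$ for the element attached to $\mu\in X_*(T)$. For dominant $\mu$ it is $[I\varpi^\mu I]$ divided by the square root of the index $[I\varpi^\mu I:I]$. The $\cA$-module $\cM^I$ is free of rank one, generated by $1_K$. Define a $\cZ$-linear map
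$$\omega:\cA\to\cZ,\qquad \omega(a):=\sum_{w\in W}w\Big(a\prod_{\alpha>0}(1-e^{-\alpha})^{-1}\Big),$$
where $\alpha$ runs over the positive roots of $\hG$. Since $\hG$ is simply connected, $\cA$ is free over $\cZ$ and the pairing $(a,b)\mapsto\omega(ab)$ is perfect (\cite{Steinberg}, \cite[\S1]{KL}).

The Casselman--Shalika formula \cite{CS} has coefficients in $\ZZ[q_v^{\pm1/2}]$, so it is valid over $k$. It says that
\begin{equation}\label{cs}
\Wh_\lambda(a1_K)(1)=\lambda(\omega(a))
\end{equation}
when $a=e^\mu$ with $\mu$ dominant. Let $\varsigma\in X_*(T)$ be half the sum of the positive roots of $\hG$. Then $e^{-\varsigma}$ is a polynomial in $e^\varsigma$ over $\cZ$, so the dominant $e^\mu$ generate $\cA$ as a $\cZ$-module. Hence (\ref{cs}) holds for all $a\in\cA$.

Let $U^-$ be the unipotent group opposite to $U$, and let $I^+\subset K$ be the preimage of $U^-(\FF_v)$. Fix a nondegenerate character $\psi$ of $U^-(\FF_v)$; as $G$ is adjoint, all such characters are conjugate. An \emph{Iwahori--Whittaker vector} in a representation of $K$ is a nonzero vector on which $I^+$ acts by $\psi$. Since $I^+$ has pro-order prime to $\ell$, the functor $(-)^{I^+,\psi}$ is exact.

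\begin{lemma}\label{local}
\begin{enumerate}
\item The space $\cM_\lambda^{I^+,\psi}$ is one-dimensional.
\item If a submodule $\cQ\subset\cM_\lambda$ has no Iwahori--Whittaker vector, then $\Wh_\lambda(\cQ)=0$ and $\cQ^I=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A double coset $K\varpi^\nu K$, with $\nu$ dominant, supports a nonzero element of $\cM^{I^+,\psi}$ exactly when $\nu=\mu+\varsigma$ with $\mu$ dominant. That element $\varphi_\mu$ is unique up to a scalar. The convolution of $\varphi_0$ with $[K\varpi^\mu K]$ is a unit times $\varphi_\mu$, plus lower terms. So $\cM^{I^+,\psi}$ is free of rank one over $\cZ$.

(2) The first assertion is the well-known fact that a generic representation of depth zero has an Iwahori--Whittaker vector. We recall the proof. Suppose $\Wh_\lambda(\cQ)\ne0$. For $y$ in the apartment of $T$, let $G_y$ be the parahoric subgroup and $G_y^+$ its pro-unipotent radical. Call $y$ \emph{good} if some $\xi\in\Wh_\lambda(\cQ)$ with $\xi(1)\neq0$ is fixed by $G_y^+$. Good points exist, because subquotients of $\cM$ have depth zero (\cite[II.5]{Vig}) and the $U(F_v)$-translates of the apartment cover the building. They form a closed set.

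Let $y_0$ be the vertex where every simple root of $G$ takes the value $1$. If $y$ is good then $\psi_0$ is trivial on $U(F_v)\cap G_y^+$, which means that $y_0-y$ is dominant. Averaging $\xi$ against $\psi_0^{-1}$ over $U(F_v)\cap G_y$ does not change $\xi(1)$, so we may assume that this group acts on $\xi$ by $\psi_0$. Suppose $y\ne y_0$, and move $y$ slightly toward $y_0$ to a point $y'$. The group $G_{y'}^+$ is generated by $G_y^+$ and the root subgroups of $G_y$ for the roots $\beta$ with $\beta(y_0-y)>0$. These roots are positive, and if $\beta$ is simple then $\beta(y)<1$. So $\psi_0$ is trivial on these root subgroups, and $y'$ is good. It follows that $y_0$ is good. As $y_0$ is conjugate to the origin, a translate of the averaged function at $y_0$ is an Iwahori--Whittaker vector. By exactness $\cQ$ has one too, a contradiction.

Finally, $\cQ^I$ is an ideal of $\cM_\lambda^I=\cA\otimes_{\cZ,\lambda}k$. By (\ref{cs}) it lies in the kernel of $\omega$, so it is zero because the pairing is perfect.
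\end{proof}

\section{Iwahori--Whittaker sheaves}

\subsection{Known results}
Let $\FF=\overline{\FF}_q$ and choose $\bar v\in X(\FF)$ above $v$. Let $LG$ be the loop group at $\bar v$, and let $\bK,\bI,\bI^+$ be the subgroups corresponding to $K,I,I^+$. Let $\pi:\Fl=LG/\bI\to\Gr=LG/\bK$ be the projection. Put $m=\dim U$ and $r=\dim T$.

We work with bounded constructible complexes of $k$-sheaves, and ignore Tate twists. For $P\in\{\bI,\bK\}$, let $D_P$ be the $P$-equivariant derived category of $LG/P$. It is monoidal under convolution, with unit $\delta$. The geometric Satake equivalence attaches a perverse sheaf $\cS_V\in D_\bK$ to each representation $V$ of $\hG$. For $y$ in the extended affine Weyl group we have the standard, costandard and simple objects $\Delta_y,\nabla_y,\IC_y\in D_\bI$. Recall that $\Delta_{y^{-1}}$ is inverse to $\nabla_y$, and that $\IC_{y^{-1}}$ is dual to $\IC_y$.

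We also write $\psi$ for a nondegenerate Artin--Schreier local system on $U^-$. Let $D_\psi(\Fl)$ and $D_\psi(\Gr)$ be the $(\bI^+,\psi)$-equivariant derived categories. Let $\cW\in D_\psi(\Fl)$ be the extension of $\psi[m]$ from the open cell $U^-B/B$ of $G/B=\bK/\bI$; this extension is clean. We will use the following results.

\begin{enumerate}[label=(W\arabic*)]
\item (\cite{AB}, \cite[\S7]{BRR}.) The functor $\cW*(-):D_\bI\to D_\psi(\Fl)$ is t-exact and kills $\IC_w$ for $1\ne w\in W$. The objects $\Delta^\psi_y:=\cW*\Delta_y$ and $\nabla^\psi_y:=\cW*\nabla_y$ depend only on the coset $Wy$. They are the standard and costandard objects of $D_\psi(\Fl)$.
\item (\cite{Gai}, \cite{AR}.) Nearby cycles define a monoidal functor $V\mapsto Z_V\in D_\bI$, with natural isomorphisms $Z_V*\cF\cong\cF*Z_V$ and $\pi_*Z_V\cong\cS_V$.
\item (\cite[\S\S7--8]{BRR}.) If $V$ is a tilting module, then $\cW_V:=\cW*Z_V$ is a tilting perverse sheaf. Its standard and costandard multiplicities are the weight multiplicities of $V$. The hypotheses on $\ell$ in \cite{BRR} follow from $\ell>h+1$.
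\item (\cite[\S3]{BGMRR}.) Let $x$ be the shortest element of $W\varpi^\varsigma W$, and put $\cU:=\pi_*\nabla_x^\psi\in D_\psi(\Gr)$. The functor $V\mapsto\cU*\cS_V$ induces isomorphisms
$$\Ext^j_{\hG}(V,V')\cong\Hom(\cU*\cS_V,\cU*\cS_{V'}[j])\qquad(j\in\ZZ).$$
\end{enumerate}

Apply (W3) to an indecomposable tilting module, and consider the open stratum of the support. We find that every double coset of $W$ contains an element $y$ for which there are exact sequences
\begin{equation}\label{tilting}
0\to\Delta^\psi_y\to\cW_V\to\cC_\Delta\to0,\qquad 0\to\cC_\nabla\to\cW_V\to\nabla^\psi_y\to0 .
\end{equation}
Here $V$ is tilting, $\cC_\Delta$ has a standard filtration, $\cC_\nabla$ has a costandard filtration, and all terms are supported on the closure of $\bK y\bK/\bI$.

\subsection{Two adjunctions}
Because $\cW$ is clean, convolution with $\cW$ is $*$-averaging over $(U^-,\psi)$, shifted by $m$. So for $\cG\in D_\psi(\Fl)$ and $\cF\in D_\bI$ we have
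\begin{equation}\label{adj}
\Hom(\cG,\cW*\cF)=\Hom_{\Fl}(\cG,\cF[m]),
\end{equation}
where equivariance is forgotten on the right. It follows that $\cW*(-)$ has the left adjoint
$$\Av:=\mathrm{pr}_![m+2r].$$
Here $\mathrm{pr}$ is the $B$-torsor $[\bK_1\backslash\Fl]\to[\bI\backslash\Fl]$, and $\bK_1=\ker(\bK\to G)$. The same holds on $\Gr$. The functor $\Av$ commutes with $\pi^!$ and with convolution on the right. By adjunction and (W1),
\begin{equation}\label{kill}
\IC_w*\Av\cG=0\qquad(1\neq w\in W).
\end{equation}

Put $\cT:=\Av\cW$. It is supported on $G/B$. By (W1) it lies in perverse degrees $\le0$, and
\begin{equation}\label{invariant}
\cT*\Delta_w\cong\cT\cong\cT*\nabla_w\qquad(w\in W).
\end{equation}
The counit $\cT\to\delta$ is nonzero and $\delta$ is simple. So its fibre $\cT'$ also lies in perverse degrees $\le0$. Thus $\cT$ and $\cT'$ are iterated extensions of objects $\IC_w[i]$ with $w\in W$ and $i\ge0$.

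The second adjunction is between the functors
\begin{align*}
\sF&:D_\psi(\Fl)\to D_\psi(\Gr), &\sF(\cG)&:=\pi_*(\cG*\nabla_x),\\
\sR&:D_\psi(\Gr)\to D_\psi(\Fl), &\sR(\cG)&:=\pi^!\cG*\Delta_{x^{-1}},
\end{align*}
where $\sR$ is the right adjoint. We have $\sF(\cW)=\cU$, and (W2) gives $\sF(\cW_V)\cong\cU*\cS_V$, naturally in $V$.

\subsection{A criterion for surjectivity}
The next proposition is the main local step.

\begin{prop}\label{criterion}
Let $(\Phi^j)_{j\in\ZZ}$ be a cohomological functor on $D_\psi(\Fl)$. Suppose that
\begin{enumerate}
\item for each $\cG$ we have $\Phi^j(\cG)=0$ for $j\gg0$,
\item $\Phi^j(\cG*\IC_w)=0$ for all $j$, all $\cG$, and all $1\neq w\in W$,
\item $\Phi^j(\cW_V)=0$ for all $j>0$ and all tilting modules $V$.
\end{enumerate}
Then the unit $\cW\to\sR(\cU)$ induces a surjection on $\Phi^0$.
\end{prop}
\begin{proof}
Let $\cG$ be the fibre of the unit. We will show that $\Phi^j(\cG)=0$ for $j>0$.

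\smallskip\noindent\textbf{Claim 1:} $\Phi^j(\nabla^\psi_y)=0$ for all $y$ and all $j>0$.

For a simple reflection $s\in W$, the composition factors of $\Delta_s$ and $\nabla_s$ are $\delta$ and $\IC_s$. By (2), convolution on the right with either of them does not change $\Phi^j$. So $\Phi^j(\nabla_y^\psi)$ depends only on $WyW$. Let $y$ range over the finitely many strata in the closure of a given $\bK$-double coset. Let $t$ be the largest integer such that $\Phi^t(\nabla_y^\psi)\ne0$ for one of them, and suppose $t>0$. We may take $y$ as in (\ref{tilting}). In the exact sequence
$$\Phi^t(\cW_V)\to\Phi^t(\nabla^\psi_y)\to\Phi^{t+1}(\cC_\nabla)$$
the left term vanishes by (3), and the right term vanishes by the choice of $t$. This is a contradiction.

\smallskip\noindent\textbf{Claim 2:} $\Hom(\cW_V,\cG*\cT[j])=0$ for all tilting $V$ and all $j>0$.

Both $\cW_V$ and $\cW$ are tilting, so $\Hom(\cW_V,\cW[j])=0$ for $j>0$. By adjunction and (W4),
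$$\Hom(\cW_V,\sR(\cU)[j])=\Hom(\cU*\cS_V,\cU[j])=\Ext_{\hG}^j(V,k).$$
This vanishes for $j>0$. For $j=0$ each of its elements comes from a map $V\to k$, and hence lifts to a map $\cW_V\to\cW$. Therefore $\Hom(\cW_V,\cG[j])=0$ for $j>0$. For $1\ne w\in W$ we have $\cW_V*\IC_{w^{-1}}=0$ by (W1) and (W2), so $\Hom(\cW_V,\cG*\IC_w[j])=0$ for all $j$. The claim follows, since $\cT$ is an iterated extension of the $\IC_w[i]$ with $i\geq 0$.

\smallskip\noindent\textbf{Claim 3:} $\Hom(\Delta_y^\psi,\cG*\cT[j])=0$ for all $y$ and all $j>0$.

These groups are the costalks of $\cG*\cT$, so only finitely many are nonzero. By (\ref{invariant}) they depend only on $WyW$. Let $t$ be the largest degree in which one of them is nonzero, suppose $t>0$, and take $y$ as in (\ref{tilting}). The exact sequence
$$\Hom(\cW_V,\cG*\cT[t])\to\Hom(\Delta^\psi_y,\cG*\cT[t])\to\Hom(\cC_\Delta,\cG*\cT[t+1])$$
then contradicts Claim 2.

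\smallskip
Claim 3 says that $\cG*\cT$ is an iterated extension of objects $\nabla_y^\psi[i]$ with $i\ge0$. By Claim 1, $\Phi^j(\cG*\cT)=0$ for $j>0$. Finally, suppose that $t$ is the largest integer with $\Phi^t(\cG)\neq0$. By (2) we have $\Phi^{t+1}(\cG*\cT')=0$. So $\Phi^t(\cG*\cT)\to\Phi^t(\cG)$ is surjective, and $t\le0$.
\end{proof}

We will also need to relate $\sR(\cU)$ to spherical level. Let $\pi':[\bI\backslash\Gr]\to[\bK\backslash\Gr]$ be the projection, and put
\begin{equation}\label{BC}
\cB:=\Delta_{x^{-1}}*\Av\cU,\qquad \cC:=\pi'_!\cB[2m]\in D_\bK.
\end{equation}

\begin{lemma}\label{spherical}
The complex $\cC$ lies in perverse degrees $\le0$, and ${}^pH^0(\cC)\cong\delta$.
\end{lemma}
\begin{proof}
The functor $\pi'_![2m]$ is left adjoint to $\pi'^*$. Therefore
\begin{align*}
\Hom(\cC,\cS_V[j])&=\Hom(\Av\cU,\nabla_x*\cS_V[j])\\
&=\Hom(\cU,\cU*\cS_V[j])=\Ext^j_{\hG}(k,V),
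\end{align*}
naturally in $V$. This is zero for $j<0$, and it is $\Hom(\delta,\cS_V)$ for $j=0$.
\end{proof}

\section{The Deligne--Lusztig transform of $\cT$}\label{finite}

Let $\phi$ be the $q_v$-Frobenius of $G$, and also that of $LG$. Let $\sL(g):=g^{-1}\phi(g)$ be the Lang map, and put $\sG:=G(\FF_v)$. If $\cF\in D_\bI$ is supported on $G/B$, we pull it back along $\sL:G/B\to[B\backslash G/B]$ and set
$$E(\cF):=R\Gamma_c(G/B,\sL^*\cF)\in D^b(k[\sG]).$$
For example, $E(\Delta_w)=R\Gamma_c(X_w,k)[|w|]$, where $X_w$ is the Deligne--Lusztig variety and $|w|$ is the length of $w$. Let $Y_w\to X_w$ be the usual $T^{w\phi}$-torsor. A $k[\sG]$-module is \emph{generic} if it has a $(U^-(\FF_v),\psi)$-eigenvector.

The following is a form of the known relation between the big tilting sheaf and the Gelfand--Graev representation (see \cite{Eteve}, \cite[\S4]{Zhu}, \cite[Appendix A]{SY}). We prove the version we need.

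\begin{prop}\label{GG}
The complex $E(\cT)$ lies in degrees $\le0$, and every simple quotient of $H^0(E(\cT))$ is generic.
\end{prop}
\begin{proof}
View $\cT$ as a $G$-equivariant complex on $(G/B)^2$, so that $\cT[m]$ lies in perverse degrees $\le0$. Let $\Omega\subset(G/B)^2$ be the open set of pairs $(B_1,B_2)$ with $B_2$ opposite to $\phi(B_1)$. It is finite over $G/T$, hence affine. The map $(g_1,g_2)\mapsto(g_1^{-1}g_2,g_2^{-1}\phi(g_1))$ is \'etale, so smooth base change gives
$$E(\cT*\nabla_{w_0})=R\Gamma(\Omega,\cT[m]),$$
where $w_0$ is the longest element of $W$. The first assertion follows from (\ref{invariant}) and Artin's vanishing theorem.

A module is generic if and only if its dual is. So for the second assertion it suffices to show that $E(\cT)\otimes^L_{k[\sG]}M=0$ for every non-generic simple module $M$. For a character $\theta:T^{w\phi}\to k^\times$, the generalized $\theta$-component of $R\Gamma_c(Y_w,k)$ lies in the unipotent blocks if $\theta=1$, and outside them otherwise (\cite{BM}, \cite[\S9]{BoR}). In particular all the $E(\Delta_w)$, and hence $E(\cT)$, lie in the unipotent blocks. We may therefore assume that $M$ does too.

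Let $\cL_M$ be the local system on $G$ attached to $M$ by the Lang torsor. Base change and the formula for $\Av$ give
\begin{equation}\label{torus}
E(\cT)\otimes^L_{k[\sG]}M=R\Gamma_c(U^-B,\psi\otimes\cL_M)[2m+2r]=R\Gamma_c(T,\cN)[2r],
\end{equation}
where $\cN$ is the $!$-pushforward of $\psi\otimes\cL_M[2m]$ along $U^-TU\to T$. The fibres of this map are affine spaces of dimension $2m$. By Artin's theorem, $\cN$ lies in degrees $\ge0$.

We compute $\cN$ by first pushing $\cL_M$ forward to a complex $\cF_M$ on $G/U$. This complex is equivariant for $\phi$-conjugation by $B$, which is transitive on each Bruhat cell. On the cell of $w$, the stabilizers have component group $T^{w\phi}$, and the stalk is $R\Gamma_c(Y_w,k)\otimes^L_{k[\sG]}M$ up to an even shift. As $M$ is in a unipotent block, $T^{w\phi}$ acts unipotently on the cohomology of this stalk. So $\cF_M$ is an iterated extension of shifts of pullbacks of the $\Delta_w$.

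By (\ref{adj}) and (W1), the complex $R\Gamma_c(U^-B/B,\psi\otimes\Delta_w)$ is dual to
$$R\Hom(\cW,\cW*\nabla_w)=k.$$
Thus each $\Delta_w$ contributes to $\cN$ a constant sheaf of rank one, in a fixed even degree. It follows that the cohomology sheaves of $\cN$ are unipotent local systems, and that the alternating sum of their ranks is
\begin{equation}\label{euler}
\sum_{w\in W}(-1)^{|w|}\chi\big(R\Gamma_c(Y_w,k)\otimes^L_{k[\sG]}M\big).
\end{equation}
By \cite[Theorem 10.7]{DL}, the virtual projective module $\sum_w(-1)^{|w|}[R\Gamma_c(Y_w,k)]$ is $|W|$ times the Gelfand--Graev module. Since $M$ is not generic, (\ref{euler}) is zero.

A nonzero unipotent local system on $T$ has nonzero $H_c^{2r}$. So if $\cN\neq0$, its top degree is the top degree of (\ref{torus}), which is $\le0$. Hence $\cN$ is concentrated in degree $0$, and its rank is (\ref{euler}). We conclude that $\cN=0$.
\end{proof}

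\section{Cohomology of shtukas}\label{shtukas}

\subsection{Shtukas with one leg at $v$}\label{oneleg}
For $P\in\{\bI,\bK\}$, let $G_P$ be the group scheme over $X$ that is constant away from $v$ and has the parahoric level $P$ at $v$. Let $\sigma$ denote the $q$-Frobenius of a test scheme. Let $\Sht_P$ be the stack over $\FF$ of $G_P$-bundles $\cE$ with level $N$ structure, equipped with an isomorphism $\cE\dashrightarrow\sigma^*\cE$ away from $\bar v$. As we only use \'etale cohomology, we pass to perfections when convenient.

Restriction to the formal disc at $\bar v$, iterated $\deg v$ times, gives a local shtuka $\cP\dashrightarrow\phi^*\cP$. So we have maps
$$\epsilon:\Sht_P\to[LG/_\phi P]\to[P\backslash LG/P],$$
where $/_\phi$ denotes the quotient by $\phi$-conjugation. For $\cF\in D_P$ define
$$H^j_P(\cF):=H^j_c(\Sht_P,\epsilon^*\cF),\qquad C^j_P(\cF):=H^j_c(LG/P,\sL^*\cF).$$
In both cases the support is a Deligne--Mumford stack, locally of finite type and of finite dimension. Hence these groups vanish for $j\gg0$. The first is a cohomological functor to $\TT$-modules, and the second is a cohomological functor to $k[G_v]$-modules. By Lang's theorem,
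\begin{equation}\label{induced}
C^j_\bI(\cT)=\cInd_K^{G_v}H^j(E(\cT)),\qquad C^0_\bK(\delta)=\cM.
\end{equation}

The two functors are related by uniformization (see \cite{AH}, and also \cite{LH}). The locus $\Sht_P^{\mathrm{triv}}$ where the isocrystal at $v$ is trivial is closed (\cite[\S7]{HV}). On this locus, a trivialization of the isocrystal allows one to modify the shtuka at $v$ into a shtuka without legs, that is, into a bundle defined over $\FF_q$. This gives an isomorphism
$$\Sht_P^{\mathrm{triv}}\cong[G(F)\backslash(Y\times LG/P)],\qquad Y:=G(\bA^v)/K_N,$$
under which $\epsilon$ becomes $\sL$. Restriction to the closed locus, and summation along the fibres of the covering, give maps
\begin{equation}\label{unif}
H^j_P(\cF)\longrightarrow H^j_c(\Sht_P^{\mathrm{triv}},\epsilon^*\cF)\longleftarrow k[Y]\otimes C^j_P(\cF).
\end{equation}
The left map is bijective if $\cF$ is supported on $\bK/P$. If $C_P^j(\cF)=0$ for $j>0$, then in degree $0$ the right map is the passage to $G(F)$-coinvariants, by the spectral sequence of the covering. In particular
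\begin{equation}\label{functions}
H^0_\bK(\delta)=(k[Y]\otimes\cM)_{G(F)},
\end{equation}
and the dual of this space is $S^K$.

\begin{lemma}\label{trace}
There are $\TT$-linear isomorphisms
\begin{enumerate}
\item $H^j_\bI(\cF_1*\cF_2)\cong H^j_\bI(\cF_2*\cF_1)$, for $\cF_1,\cF_2\in D_\bI$ with $\phi^*\cF_1\cong\cF_1$,
\item $H^j_\bI(\pi^*\cF)\cong H^j_\bK(\pi'_!\cF)$, for $\cF$ an $\bI$-equivariant complex on $\Gr$.
\end{enumerate}
There are corresponding $G_v$-linear isomorphisms for the groups $C^j_P$, and all of these are compatible with (\ref{unif}).
\end{lemma}
\begin{proof}
For (1), consider chains of $\bI$-torsors $\cP_0\dashrightarrow\cP_1\dashrightarrow\phi^*\cP_0$. By proper base change, the left side is the cohomology of the stack of shtukas equipped with such a chain, with coefficients $\cF_1\boxtimes\cF_2$. The partial Frobenius sends the chain to $\cP_1\dashrightarrow\phi^*\cP_0\dashrightarrow\phi^*\cP_1$. It is a universal homeomorphism, and it exchanges the two factors. Statement (2) is base change, because $[LG/_\phi\bI]\to[LG/_\phi\bK]$ is a pullback of $\pi'$.

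These operations on local shtukas do not change the isocrystal. By Beauville--Laszlo gluing they extend to global shtukas without changing anything on $X-v$. So they commute with Hecke correspondences, they preserve the trivial locus, and they lift $G_v$-equivariantly to its covering.
\end{proof}

\subsection{Excursion operators}
Let $R$ be $k$, or the ring of integers $\cO$ in a finite extension of $\QQ_\ell$. Let $\Gamma$ be a group. A \emph{$\Gamma$-system} is a family of $R$-linear functors $H_J$, indexed by finite sets $J$, from $R$-free representations of $\hG^J$ to $R[\Gamma^J]$-modules. It comes with compatible equivariant fusion isomorphisms for all maps $J\to J'$, as in \cite{Laf}. We write $H$ for $H_J$ when $J$ is a point. The following construction is due to Drinfeld, Lafforgue, and Zhu (\cite{LZ}). We check that it works over $R$.

\begin{lemma}\label{excursion}
Fix $\gamma\in\Gamma^n$. To each conjugation-equivariant morphism $a:\hG^n\to\Hom(V,V')$ one can attach a map $\Ex(a):H(V)\to H(V')$, linear in $a$ and compatible with composition. Constant morphisms act by functoriality, and the morphism $g\mapsto g_i$ acts by $\gamma_i$.
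\end{lemma}
\begin{proof}
A \emph{presentation} of $a$ is a representation $\sV$ of $\hG^{n+1}$, with maps $\iota:V\to\sV$ and $\xi:\sV\to V'$ equivariant for the diagonal, such that $a(g)=\xi\circ(1,g)\circ\iota$. Put
$$\Ex(a):=H(\xi)\circ(1,\gamma)\circ H(\iota).$$
Giving $a$ is the same as giving a $\hG$-map $V\to\Ind_{\hG}^{\hG^{n+1}}V'$. By Frobenius reciprocity, every presentation maps to this induced module, which is a union of finite free subrepresentations. So presentations exist, and any two map to a third. Hence $\Ex(a)$ is well defined and linear in $a$.

Given $a':\hG^n\to\Hom(V',V'')$, regard it as a morphism to $\Hom(R,V'^*\otimes V'')$, and choose a presentation $\sV'$ of that morphism. Then $V'\otimes\sV'$ presents $a'$, and $\sV\otimes\sV'$ presents $a'a$. By fusion we may compute both operators with $\sV'$ on a separate set of legs. The creation of $\sV'$ commutes with all operations on the other legs, so $\Ex(a'a)=\Ex(a')\Ex(a)$.
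\end{proof}

For an invariant function $a\in R[\hG^n]^{\hG}$, the endomorphism $\Ex(a)$ of $H(V)$ is the usual excursion operator.

\subsection{Vanishing at the generic point}
Let $N'$ be $N$ or $N+v$. Let $H^j_{N',J}(\sV)$ be the compactly supported cohomology of the stack of $G$-shtukas of level $N'$, with coefficients in the Satake sheaf of $\sV$, and with all legs at a geometric generic point $\bar\eta$ of $X$. The middle degree is $j=0$. With coefficients in $\cO$ we have the following results of V.~Lafforgue \cite{Laf} and Xue \cite{XueInt}.
\begin{enumerate}[label=(X\arabic*)]
\item $H^j_{N',J}(\sV)$ is finitely generated over the spherical Hecke algebra at any one place outside $N'$.
\item For each $j$, these modules form a $\TT$-linear $\Gamma$-system with continuous action, where $\Gamma$ is the Weil group of $F$.
\item The excursion operator attached to a character of $\hG$ and a Frobenius element at $u\notin N'$ is the corresponding Hecke operator at $u$.
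\end{enumerate}
By (X1), the spaces $S^K[\fm^n]$ are finite-dimensional, and a system of eigenvalues that occurs in $S^K$ takes values in a finite field. We take $\cO$ so large that its residue field contains the eigenvalues of $\fm$, and we regard $\fm$ also as an ideal of the Hecke algebra over $\cO$.

\begin{prop}\label{generic}
Let $\fm$ be stable. Then $H^j_{N'}(V)_\fm=0$ for all $j>0$ and all representations $V$ of $\hG$ over $k$.
\end{prop}
\begin{proof}
Each simple module is a quotient of a Weyl module, by a submodule with smaller highest weights. By induction it suffices to treat Weyl modules, and by the long exact sequence for reduction it suffices to treat a Weyl module $V$ over $\cO$. If $Z(\hG)$ acts nontrivially on $V$, the stack of shtukas is empty, because $\cE$ and $\sigma^*\cE$ have the same degree in $\pi_1(G)$. So assume that $Z(\hG)$ acts trivially.

Put $H:=H^j_{N'}(V)$, and suppose $H_\fm\ne0$. By (X1), $H/\fm H$ is finite and nonzero. Choose a common eigenvector of the excursion operators in $H/\fm H\otimes k$. Its eigenvalues form a $\hG$-pseudocharacter. This extends continuously to $\Gal(\overline F/F)$, since the modules $H^j_{N',J}(\sV)/\fm$ are finite. So it comes from a continuous semisimple $\rho$ (\cite[\S11]{Laf}, \cite[\S4]{BHKT}), and $\rho$ is a parameter of $\fm$ by (X3).

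Choose $\gamma\in\Gamma^n$ such that $z:=\rho(\gamma)\in\hG^n(k)$ generates the finite image of $\rho$. By stability, the conjugation orbit of $z$ is closed and its stabilizer in $\hG/Z(\hG)$ is trivial. By the \'etale slice theorem \cite{BaR}, the map $\hG_k^n\to\hG_k^n/\!/\hG$ is a $\hG/Z(\hG)$-torsor over a neighbourhood of the image of $z$. Therefore, for any representation $V'$ over $k$ with trivial central character, the values at $z$ of the equivariant morphisms $\hG^n_k\to V'$ span $V'$.

We need such morphisms over $\cO$. For a sufficiently large Steinberg module $\mathrm{St}$, the lattice $V':=V\otimes\mathrm{St}\otimes\mathrm{St}^*$ has a good filtration, and it surjects onto $V$. The conjugation module $\cO[\hG^n]$ also has a good filtration. Hence $H^1(\hG,\cO[\hG^n]\otimes V')=0$ (see \cite[II.4 and Appendix B]{Jantzen}), so equivariant morphisms to $V'$ lift from the residue field to $\cO$. Projecting to $V$, we obtain equivariant morphisms $b_1,\dots,b_d:\hG^n\to V$ over $\cO$ whose values at $z$ form a basis of $V\otimes k$.

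The function $a:=\det(b_1,\dots,b_d)$ is invariant, and $a(z)\neq0$. Cramer's rule gives equivariant morphisms $a_i:\hG^n\to V^*$ with $\sum_ib_ia_i=a\cdot\mathrm{id}_V$. By Lemma~\ref{excursion},
$$\Ex(a)=\sum_i\Ex(b_i)\Ex(a_i)\quad\text{on }H.$$
Each term factors through $H^j_{N'}(\cO)$. This is the cohomology of a discrete stack, so it vanishes for $j>0$. Hence $\Ex(a)=0$. But $\Ex(a)$ has the nonzero eigenvalue $a(z)$, a contradiction.
\end{proof}

\subsection{Specialization to $v$}
We now combine the fixed leg at $\bar v$ with moving legs. Put $X':=(X-N-v)_\FF$. For $\cF\in D_P$, consider the stack of chains of $G_P$-bundles with level $N$ structure
$$\cE\dashrightarrow\cE_0\dashrightarrow\cE_1\dashrightarrow\cdots\dashrightarrow\cE_n=\sigma^*\cE,$$
where the modifications take place at $\bar v,x_1,\dots,x_n$, with $x_i\in X'$. Its cohomology with compact support, with coefficients $\cF\boxtimes\cS_{V_1}\boxtimes\dots\boxtimes\cS_{V_n}$, gives \'etale sheaves $\cH^j(\cF;V_1,\dots,V_n)$ on $(X')^n$. The same definition applies to any representation of $\hG^n$. Fusion and the partial Frobenius isomorphisms for the legs $x_i$ are those of \cite[\S4]{Laf} and \cite{XueInt}. The maps that define them do not alter the local shtuka at $v$, so the factor $\cF$ is carried along.

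The next two statements adapt Xue's proof of smoothness \cite{XueSm}. Stronger theorems on nearby cycles are proved in \cite{Salmon,EX}. We only need injectivity, and we give the argument.

\begin{lemma}\label{diagonal}
For $\cH:=\cH^j(\cF;V_1,V_2)$, any specialization map from the stalk at a geometric generic point of the diagonal to the stalk at a geometric generic point of $(X')^2$ is injective.
\end{lemma}
\begin{proof}
Represent an element of the kernel by a section $c$ on a connected \'etale neighbourhood. It vanishes on a dense open set. Choose a closed point on the lifted diagonal, lying over $(\bar u,\bar u)$ for some place $u$. Restrict $c$ to the strict henselization $\mathbb D$ of $(X')^2$ at this point. Let $\tau$ be the map of $\mathbb D$ given by the $q^{\deg u}$-Frobenius in the first variable. The corresponding partial Frobenius is an automorphism $\Fr$ of $\cH(\mathbb D)$, and
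$$\supp(\Fr\,c)=\tau^{-1}(\supp c).$$

The stalks with all legs at $\bar u$ form a $\ZZ$-system, in which the leg labelled $V_2$ is passive. Apply Lemma~\ref{excursion} to the Cayley--Hamilton identity for $V_1$. We obtain a monic equation for $\Fr$ of degree $d=\dim V_1$, whose coefficients are excursion operators commuting with $\Fr$. Such an operator creates legs at $\bar u$, applies a partial Frobenius to them, and annihilates them. This can be done while $x_1$ and $x_2$ vary. So the coefficients are endomorphisms of the sheaf $\cH$, and they do not enlarge supports.

It follows that all the sets $\tau^{-n}(\supp c)$, for $n\geq0$, lie in the proper closed subset $\bigcup_{i<d}\tau^{-i}(\supp c)$ of $\mathbb D$. If $\supp c$ contained the diagonal, this subset would contain infinitely many distinct curves. That is impossible, so $c$ vanishes at the generic point of the diagonal.
\end{proof}

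Let $\Sigma$ be the normalization in $\bar\eta$ of the strict henselization of $X_\FF$ at $\bar v$, and let $o$ be its closed point. The local Hecke stack of $G_P$ over $\Sigma$ has spherical generic fibre, and its special fibre is $[P\backslash LG/P]$. The sheaf $\cS_V$ has a unique universally locally acyclic extension to it (\cite[Theorem 1.7]{HS}). By uniqueness, this extension is monoidal in $V$. Its special fibre $Z_V^P$ is $Z_V$ if $P=\bI$, and is $\cS_V$ if $P=\bK$.

Using these extensions, we define $\cH^j(\cF;V_1,\dots,V_n)$ on $\Sigma^n$, the product being taken over $\FF$. Proper base change for the convolution maps gives two rules. The restriction to $x_1=o$ is $\cH^j(\cF*Z^P_{V_1};V_2,\dots,V_n)$. The restriction to $x_i=x_{i+1}$ is obtained by replacing the pair $V_i,V_{i+1}$ with $V_i\otimes V_{i+1}$.

\begin{prop}\label{specialization}
The $\TT$-linear specialization map
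$$H^j_P(\cF*Z_V^P)=\cH^j(\cF;V)_o\longrightarrow\cH^j(\cF;V)_{\bar\eta}$$
is injective.
\end{prop}
\begin{proof}
Consider $\cH:=\cH^j(\cF*Z_V^P;V^*,V)$ on $\Sigma^2$. Coevaluation $k\to V\otimes V^*$ gives a map from $\cH^j(\cF;V)$ to the restriction of $\cH$ to $\{o\}\times\Sigma$. Evaluation $V^*\otimes V\to k$ gives a map from the restriction of $\cH$ to the diagonal to the constant sheaf with value $H^j_P(\cF*Z_V^P)$. At the point $(o,o)$, the composite of these two maps is the identity.

Let $c$ be in the kernel of specialization, and let $c'\in\cH_{(o,o)}$ be its image under coevaluation. View $c'$ as a section on the strict henselization of $\Sigma^2$ at $(o,o)$. This scheme is irreducible, being a limit of strict henselizations of products of smooth curves. The section $c'$ vanishes at $(o,\bar\eta)$, hence at the generic point. By Lemma~\ref{diagonal} it vanishes at the generic point of the diagonal. Its image under evaluation is therefore a section of a constant sheaf on $\Sigma$ that vanishes at $\bar\eta$. That image is $c$, so $c=0$.
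\end{proof}

\begin{cor}\label{vanishing}
Let $\fm$ be stable. For all $j>0$ and all $V$,
$$H^j_\bK(\cS_V)_\fm=0\qquad\text{and}\qquad H^j_\bI(\cT*Z_V)_\fm=0.$$
\end{cor}
\begin{proof}
The first statement follows from Propositions~\ref{generic} and~\ref{specialization}, with $P=\bK$ and $\cF=\delta$.

For the second, we must show that $\cH^j(\cT;V)_{\bar\eta}$ vanishes after localization. Let $\mathcal X$ be the stack of $G$-shtukas of level $N$ with one leg, at $\bar\eta$. The stack of level $N+v$ is a $\sG$-torsor over $\mathcal X$. So a complex $M$ of finite-dimensional $k[\sG]$-modules defines a complex $\underline M$ on $\mathcal X$. Since $\cT$ is supported on $\bK/\bI$, forgetting the Iwahori structure is a fibration over $\mathcal X$ with fibre $G/B$, and
$$\cH^j(\cT;V)_{\bar\eta}=H^j_c\big(\mathcal X,\cS_V\otimes\underline{E(\cT)}\big).$$

For a module $M$, the group $H_c^j(\mathcal X,\cS_V\otimes\underline M)_\fm$ vanishes for large $j$, uniformly in $M$. If $M$ is free it vanishes for all $j>0$, by Proposition~\ref{generic} at level $N+v$. Writing $M$ as a quotient of a free module, we see by descending induction on $j$ that it vanishes for all $M$ and all $j>0$. By Proposition~\ref{GG}, $E(\cT)$ lies in degrees $\le0$, and the result follows.
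\end{proof}

\section{The main theorem}

Let $\fm^\vee$ be the image of $\fm$ under the involution of $\TT$ induced by $g\mapsto g^{-1}$. Its parameters are obtained from those of $\fm$ by the Chevalley involution, so $\fm^\vee$ is stable when $\fm$ is.

\begin{prop}\label{IW}
Let $\fm$ be stable, and let $f\in S^K[\fm]$ be nonzero. Then $\langle G_v\cdot f\rangle$ contains an Iwahori--Whittaker vector.
\end{prop}
\begin{proof}
With $\cB$ and $\cC$ as in (\ref{BC}), Lemma~\ref{trace} gives isomorphisms
$$H^0_\bI(\Av\sR(\cU))=H^0_\bI(\pi^!\Av\cU*\Delta_{x^{-1}})\cong H^0_\bI(\pi^*\cB[2m])\cong H^0_\bK(\cC).$$
Using the unit $\cW\to\sR(\cU)$, and the map $\cC\to\delta$ of Lemma~\ref{spherical}, we obtain
$$\beta:H^0_\bI(\cT)\longrightarrow H^0_\bI(\Av\sR(\cU))\cong H^0_\bK(\cC)\longrightarrow H^0_\bK(\delta).$$

We claim that $\beta$ is surjective after localization at $\fm^\vee$. For the first arrow, apply Proposition~\ref{criterion} to $\Phi^j(\cG):=H^j_\bI(\Av\cG)_{\fm^\vee}$. Hypothesis (1) was noted in \S\ref{oneleg}. Hypothesis (2) follows from Lemma~\ref{trace}(1) and (\ref{kill}). Hypothesis (3) is Corollary~\ref{vanishing}, since $\Av\cW_V=\cT*Z_V$. For the second arrow, the fibre of $\cC\to\delta$ is an iterated extension of objects $\cS_V[i]$ with $i\geq1$. Its localized $H^1_\bK$ vanishes by Corollary~\ref{vanishing}. This proves the claim.

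By (\ref{functions}), $f$ is a nonzero linear form on $H^0_\bK(\delta)/\fm^\vee$. By the claim, $f\circ\beta\neq0$.

Now perform the same sequence of operations on the groups $C^0_P$. By (\ref{induced}), this gives a map of $k[G_v]$-modules
$$\beta_v:\cInd_K^{G_v}H^0(E(\cT))\longrightarrow\cM.$$
Lemma~\ref{trace} and (\ref{unif}) give a commutative square
$$\begin{array}{ccc}
k[Y]\otimes C^0_\bI(\cT)&\xrightarrow{\ 1\otimes\beta_v\ }&k[Y]\otimes\cM\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^0_\bI(\cT)&\xrightarrow{\quad\beta\quad}&H^0_\bK(\delta).
\end{array}$$
The left arrow is surjective, because $C_\bI^j(\cT)=0$ for $j>0$ by Proposition~\ref{GG}. Let $p_f:\cM\to\langle G_v\cdot f\rangle$ be the map $1_K\mapsto f$. The linear form $f$ sends $y\otimes\varphi\in k[Y]\otimes\cM$ to the value of $p_f(\varphi)$ at $y$. Since $f\circ\beta\ne0$, we conclude that $p_f\circ\beta_v\neq0$.

By Frobenius reciprocity there is a nonzero $K$-map $H^0(E(\cT))\to\langle G_v\cdot f\rangle$. Its image has a simple quotient, which is generic by Proposition~\ref{GG}. By exactness, the image contains an Iwahori--Whittaker vector.
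\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\cZ$ acts on $f$ by $\lambda$, and let $\cQ$ be the kernel of $\cM_\lambda\to\langle G_v\cdot f\rangle$. By Proposition~\ref{IW} and Lemma~\ref{local}(1), $\cQ$ has no Iwahori--Whittaker vector. By Lemma~\ref{local}(2), $\Wh_\lambda$ factors through $\langle G_v\cdot f\rangle$, which is therefore generic.

In general, the finite-dimensional space $\cZ f$ contains an eigenvector. So $\langle G_v\cdot f\rangle$ has a generic submodule, and it is generic because the functor of $(U(F_v),\psi_0)$-coinvariants is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degeneracy}]
The kernel is a union of finite-dimensional $\TT\otimes\cZ$-modules. If it is nonzero, it contains a nonzero vector killed by $\fm$ on which $\cZ$ acts by a character $\lambda$. Let $S_0$ be the $\lambda$-eigenspace in $S^K[\fm]$. Since $\cA$ is free over $\cZ$, this vector lies in $\cA\otimes_\cZ S_0=\cM_\lambda^I\otimes S_0$.

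Let $\cQ$ be the kernel of $\cM_\lambda\otimes S_0\to S$. It suffices to show that $\cQ^I=0$. By Lemma~\ref{local}(1), an Iwahori--Whittaker vector in $\cM_\lambda\otimes S_0$ has the form $\varphi_0\otimes f$. By Proposition~\ref{IW}, no such vector lies in $\cQ$. So for each linear form on $S_0$, the image of $\cQ$ in $\cM_\lambda$ has no Iwahori--Whittaker vector. By Lemma~\ref{local}(2), these images have no nonzero $I$-fixed vectors, and hence $\cQ^I=0$.
\end{proof}

\section{Application of Theorem~\ref{degeneracy} to level raising}

For $K'\in\{K,I\}$, the $\cO$-valued cusp forms of level $K_NK'$ form a finite free $\cO$-module. Let $L^{K'}_\fm$ be its $\fm$-component. Since $N\neq0$, the stabilizers of $G(F)$ on $G(\bA)/K_NK'$ have order prime to $\ell$. So the Petersson pairing takes values in $\cO$.

\begin{lemma}\label{cusp}
If $\fm$ is stable, then $S_\fm^{K'}=L_\fm^{K'}\otimes_\cO k$, and the pairing $L^{K'}_\fm\times L^{K'}_{\fm^\vee}\to\cO$ is perfect.
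\end{lemma}
\begin{proof}
Let $C$ be the module of compactly supported $\cO$-valued automorphic functions of level $N+v$, and let $Q$ be its quotient by the cusp forms. Excursion operators commute with constant terms (\cite{XueInt}). So they act on $Q$, and $\Ex(a)$ kills $Q$ if $a$ vanishes on $\widehat M^n$ for every proper Levi subgroup $\widehat M$.

Suppose $Q_\fm\neq0$. The proof of Proposition~\ref{generic} then gives a function $a=\det(b_1,\dots,b_d)$, with $b_i:\hG^n\to\Lie\hG$ equivariant, such that $\Ex(a)$ does not kill $Q$. But on $\widehat M^n$ the values of the $b_i$ are fixed by the centre of $\widehat M$, so $a$ vanishes there. Hence $Q_\fm=0$, and likewise $Q_{\fm^\vee}=0$.

Let $C'\subset C$ be the submodule of functions of level $K_NK'$. We have shown that $C'_{\fm^\vee}=L^{K'}_{\fm^\vee}$. The $\cO$-dual of this module is a module of automorphic functions containing $L_\fm^{K'}$. It has the same rank as $L_\fm^{K'}$, because the Petersson pairing on cusp forms is nondegenerate. As $L_\fm^{K'}$ is saturated in the module of all functions, the two are equal. Finally, $S^{K'}_\fm=\Hom_\cO(C'_{\fm^\vee},k)=L^{K'}_\fm\otimes k$.
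\end{proof}

\begin{proof}[Proof of Corollary~\ref{raising}]
Suppose that every cuspidal representation contributing to $L^I_\fm$ is unramified at $v$. Passing to contragredients, the same holds for $\fm^\vee$. An irreducible unramified representation is generated by its spherical vector. So the map $\cA_\cO\otimes_{\cZ_\cO}L^K_{\fm^\vee}\to L^I_{\fm^\vee}$ has finite cokernel. Its reduction is injective by Theorem~\ref{degeneracy} and Lemma~\ref{cusp}, so it is an isomorphism. Thus $S^I_{\fm^\vee}$ is generated by $S^K_{\fm^\vee}$ under the Iwahori--Hecke algebra $\cH(G_v,I)$.

Let $\tr:S^I\to S^K$ be the sum over $K/I$, and let $\lambda$ be the character by which $\cZ$ acts on $f$. Macdonald's formula \cite{Mac} says that
$$\tr(af)=q_v^m\,\lambda(\omega(ac))\,f,\qquad c:=\prod_{\alpha>0}(1-q_v^{-1}e^{-\alpha}),$$
when $a=e^\mu$ with $\mu$ dominant. As with (\ref{cs}), the identity follows for all $a\in\cA$.

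By hypothesis, $c$ vanishes at a Weyl conjugate of $s$. So $c$ is not a unit in the artinian ring $\cA\otimes_{\cZ,\lambda}k$, and this ring has a nonzero element $a$ with $ac=0$. The form $f':=af$ is nonzero by Theorem~\ref{degeneracy}, and $\tr(\cA f')=0$. Now $\cH(G_v,I)=\sum_{w\in W}[IwI]\cA$, and $\tr\circ[IwI]=q_v^{|w|}\tr$. Therefore $\tr(\cH(G_v,I)f')=0$.

The map $\tr$ is adjoint to the inclusion of $K$-fixed forms. So $f'$ is orthogonal to $\cH(G_v,I)S^K_{\fm^\vee}=S^I_{\fm^\vee}$. This contradicts Lemma~\ref{cusp}.
\end{proof}

\end{document}
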